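\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[The water wave flow map above scaling]
{On the breakdown of H\"older continuity of the water wave flow map above scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the water wave system in $\R^3$ has no H\"older continuous flow map, whatever the exponent and whatever the loss of derivatives, on small balls of Sobolev spaces that are strictly more regular than the scale invariant one. For pure gravity waves this holds in $H^{s-\frac12}\times H^s$ for $s<\frac52+\frac1{20}$. Well-posedness with weak Lipschitz dependence, which is known for $s\ge\frac52+\frac1{12}$, therefore does not extend down to the scaling exponent $\frac52$. For gravity-capillary waves the same holds in $H^{s+\frac12}\times H^s$ for $s<\frac32+\frac3{40}$. The cause is an unstable wave packet which a long wave keeps from dispersing.
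\end{abstract}

\maketitle

\section{Introduction}

An infinitely deep, irrotational, ideal fluid below the graph $z=h(t,x)$, $x\in\R^2$, is described by $h$ and the trace $\psi$ of the velocity potential. With gravity $g\ge0$ and surface tension $\tau\ge0$, the pair $u=(h,\psi)$ satisfies
\begin{equation}\label{ww}
\left\{
\begin{aligned}
\p_t h&=G(h)\psi,\\
\p_t\psi&=-gh+\tau\dv\Big(\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}\Big)-\frac12|\nabla\psi|^2+\frac12(1+|\nabla h|^2)B^2 .
\end{aligned}\right.
\end{equation}
Here $G(h)$ is the Dirichlet-Neumann operator, and
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h
\]
are the vertical and horizontal velocities at the surface. The data spaces and their scale invariant exponents are
\[
X^s=H^{s-\frac12}\times H^s,\quad s_c=\tfrac52\quad(\tau=0),\qquad\quad
X^s=H^{s+\frac12}\times H^s,\quad s_c=\tfrac32\quad(\tau>0).
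\]

For $\tau=0$, local well-posedness is due to Wu \cite{Wu}; see also Lannes \cite{Lannes}. Alazard-Burq-Zuily \cite{ABZg} reached $s>s_c+\frac12$, and Strichartz estimates lowered this exponent further \cite{Aig}. In such results $\psi$ is measured through the good unknown $\psi-T_Bh$ of \cite{AM}, where $T_B$ is the paraproduct. Recently Ifrim-Pineau-Tataru \cite{IPT} proved well-posedness for $s\ge s_c+\frac1{12}$, with global existence, for data that are small in the critical Besov space. In $\R^4$ they reach every $s>s_c$, and in higher dimensions the critical Besov space itself. Their notion of well-posedness includes Lipschitz dependence on the data in a weaker norm.

For $\tau>0$, well-posedness was shown for $s>3$ by Alazard-Burq-Zuily \cite{ABZ}, for $s>3-\frac3{10}$ by de Poyferr\'e-Nguyen \cite{PN}, and for $s>3-\frac37$ by Ai \cite{Ai}.

Much less is known in the negative direction. Chen-Marzuola-Spirn-Wright \cite{CMSW} studied the failure of $C^3$ regularity of the flow map on $X^s$ at the origin, and suggested $\frac52$ as the regularity threshold for pure gravity waves. They also observed that a quasilinear flow can only be expected to be regular after a loss of derivatives, so that a full ill-posedness theorem must take the whole Sobolev scale into account. This was borne out by Said \cite{Said}, who showed that uniform continuity on a fixed space fails even at high regularity, where the problem is well-posed.

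In this paper we allow an arbitrary loss of derivatives and an arbitrary H\"older exponent, in the spirit of M\'etivier \cite{Metivier}. We show that even this weak form of stability fails near the rest state, with or without surface tension, for a range of $s$ \emph{above} $s_c$. In particular, some loss relative to scaling in the three dimensional theorem of \cite{IPT} is unavoidable, in contrast with all higher dimensions. To our knowledge no obstruction of this kind above scaling was known for \eqref{ww} on $\R^2$.

\subsection{Formal argument for the onset of instability}

A packet of unit wavelength and amplitude $\eps$ feels its cubic self-interaction after a time $\eps^{-2}$. A free packet lasts that long only if its width is at least $\eps^{-1}$, and then its critical norm is at least of order one. This is why scaling appears to be the threshold.

A much narrower packet, of width $\theta^{-1}$, survives in a potential of size $\theta^2$ that travels with it. The fluid can supply this potential. When $\tau=0$, a long wave of wave number $\theta$ and slope $\theta^{5/4}$ has a Stokes drift of size $\theta^2$, and the drift shifts the frequency of short waves \cite{LHP}. Keeping such a long wave focused on the packet for a time $\eps^{-2}$ costs $\theta^3\eps^{-2}$ in squared critical norm, while the packet costs $\eps^2\theta^{-2}$. For $\eps^2\approx\theta^{5/2}$ both norms are about $\theta^{1/4}$. Rescaling the time $\eps^{-2}$ to one puts the packet at frequency $K=\theta^{-5}$, and $\theta^{1/4}=K^{-1/20}$.

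When $\tau>0$ the potential comes from the metric of the corrugated surface. We then use it only in the direction transverse to the motion.

Harmonic trapping by a prescribed rough metric underlies the counterexamples to Strichartz estimates of Smith-Tataru \cite{ST}. Here the trap must be part of the solution. Inside it we place the second excited state of the oscillator, whose weakly nonlinear instability is known from the study of condensates \cite{ZAKP}.

\subsection{Abstract argument for the breakdown of the flow map}

As in Grenier's method \cite{Grenier}, we construct two approximate solutions, accurate to any order, that start extremely close and then separate. They live far beyond the time covered by the standard energy estimates, and we do not justify them directly. Instead we note that a H\"older estimate for the flow map would itself justify them, through the telescoping sum used to analyze numerical schemes. Their separation then contradicts that same estimate.

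Let $\mathcal B^s_r$ be the set of $u_0\in H^\infty\times H^\infty$ with $\|u_0\|_{X^s}<r$. If $\tau=0$ we also require $\|B_0\|_{L^\infty}\|h_0\|_{H^s}<r$, so that the good unknown is small in $H^s$ too.

\begin{thm}\label{main}
Assume that either
\begin{itemize}
\item $\tau=0$, $g>0$ and $s<\frac52+\frac1{20}$, or
\item $\tau>0$, $g\ge0$ and $s<\frac32+\frac3{40}$.
\end{itemize}
There are no $r,T_0,C_0>0$, $N\ge0$ and $\mu\in(0,1]$ for which both of the following hold.
\begin{enumerate}
\item[(a)] Every $u_0\in\mathcal B^s_r$ gives rise to a solution of \eqref{ww} in $C^\infty([0,T_0];H^\infty)$.
\item[(b)] Any two such solutions satisfy
\[
\sup_{0\le t\le T_0}\|h(t)-\tilde h(t)\|_{H^{-N}}\le C_0\|u_0-\tilde u_0\|_{H^N\times H^N}^\mu .
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $\tau=0$, $s>\frac52$ and small $r$, property (a) follows from the global theorem of \cite{IPT}, so it is (b) that fails. The proof tolerates any fixed power of the frequency $K$ in (b), and uses only data of small slope whose norms are polynomial in $K$. Hence $\psi_0$ may be replaced in (b) by the good unknown. The threshold for well-posedness with uniform weak Lipschitz bounds on small balls thus lies in $[\frac52+\frac1{20},\frac52+\frac1{12}]$, and it is not $\frac52$.
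\end{rem}

\begin{rem}
We do not claim that the exponents are optimal. The theorem also leaves open whether a merely continuous flow map exists in this range.
\end{rem}

Section \ref{s:exp} states the result on approximate solutions and sets up a calculus for them. Section \ref{s:long} builds the trap, and Section \ref{s:cubic} the packet. Theorem \ref{main} is proved in Section \ref{s:proof}.

\section{Expansion of $\N$ on modulated profiles}\label{s:exp}

We call $\tau=0$ case G and $\tau>0$ case C. We may assume $s\ge s_c$. For $0<\theta\ll1$ put $K=\theta^{-5}$ in case G and $K=\theta^{-5/3}$ in case C. Then $\varpi=(gK+\tau K^3)^{1/2}\sim\theta^{-5/2}$. The pair
\begin{equation}\label{scale}
u^K(t,x)=\big(K^{-1}h(\varpi t,Kx),\ \varpi K^{-2}\psi(\varpi t,Kx)\big)
\end{equation}
solves \eqref{ww} exactly when $u$ solves it with coefficients $(gK,\tau K^3)/\varpi^2$. We work with this rescaled system, so that from now on
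\[
g+\tau=1,\qquad \tau=0\ \text{ in case G},\qquad g\lesssim\theta^{10/3}\ \text{ in case C}.
\]
We write it as $\Res(u):=\p_tu-\mathcal Lu-\N(u)=0$, and we set
\[
\mathcal L=\begin{pmatrix}0&|D|\\ \tau\Delta-g&0\end{pmatrix},\qquad
\omega(\xi)=(g|\xi|+\tau|\xi|^3)^{1/2},\qquad q(\xi)=\frac{\omega(\xi)}{|\xi|}.
\]

\begin{prop}\label{approx}
Let $s$ be as in Theorem \ref{main} and let $M\ge10$. For small $\theta$ there are $t_*=o(\theta^{-5/2})$ and real $u^\pm\in C^\infty([0,t_*];H^\infty)$, with Fourier support in a ball independent of $\theta$, such that for all $j,k$, uniformly in $t$ as $\theta\to0$,
\begin{enumerate}
\item[(i)] $\|\p_t^j\Res(u^\pm)\|_{H^k}+\|u^+(0)-u^-(0)\|_{H^k}\lesssim\theta^M$;
\item[(ii)] $\|u^\pm\|_{H^k}\lesssim\theta^{-5}$ and $\|\widehat{\nabla u^\pm}\|_{L^1}\lesssim\theta^{1/2}$;
\item[(iii)] $\|(u^\pm)^K\|_{X^s}\to0$;
\item[(iv)] $\|1_{|D|\le2}(h^+-h^-)(t_*)\|_{L^2}\ge\theta^2$.
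\end{enumerate}
\end{prop}

The proof is completed in Section \ref{s:cubic}.

\subsection{The Dirichlet-Neumann operator}

Our long waves have small slope but not always small height. We therefore need an expansion in which only $\nabla h$ appears.

\begin{lem}\label{DN}
If $\|\widehat{\nabla h}\|_{L^1}$ is small, then $G(h)\psi=\sum_{n\ge0}G_n(h)\psi$, where $G_n(h)\psi$ is a sum of at most $C^{n+1}$ terms of the following form. Starting from $\nabla\psi$, one applies $n$ multiplications by components of $\nabla h$ and at most $n+1$ Fourier multipliers, and then evaluates at $z=0$. The symbols of the multipliers are operators on $C_b((-\infty,0])$, uniformly bounded and smooth for $\xi\ne0$.

If $k_1,\dots,k_n,\zeta$ are the frequencies of $h,\dots,h,\psi$ and $\xi$ is their sum, the symmetrized symbol of $G_n$ is bounded by
\begin{equation}\label{symb}
C^{n+1}|k_1|\cdots|k_n|\min(|\xi|,|\zeta|).
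\end{equation}
\end{lem}

\begin{proof}
Compose the velocity potential with $(x,z)\mapsto(x,z+h(x))$, and let $W$ be the gradient of the result on $z<0$. Then
\[
\dv_{x,z}(I-Q)W=0,\qquad G(h)\psi=e_3\cdot(I-Q)W|_{z=0},\qquad
Q=\begin{pmatrix}0&\nabla h\\ \nabla h^T&-|\nabla h|^2\end{pmatrix}.
\]
Hence $W=\sum_j(\mathcal TQ)^j\nabla_{x,z}e^{z|D|}\psi$, where $\mathcal T=\nabla_{x,z}\Delta^{-1}\dv_{x,z}$ with the Dirichlet condition. By the formula for the Green function, $\mathcal T(\xi)-e_3\otimes e_3$ has a kernel which is a combination of $|\xi|e^{-|\xi||z\pm z'|}$, with coefficients polynomial in $\xi/|\xi|$ and $\operatorname{sgn}(z-z')$. This gives the stated form, and \eqref{symb} with $|\zeta|$. The bound with $|\xi|$ follows because $G_n(h)$ is symmetric.
\end{proof}

Thus $\N$, $B$ and $V$ are convergent series in $\nabla h$ and $\nabla\psi$. The first terms are classical; see \cite[Section 2]{CMSW}. The symbols of $G_1$ and $G_2$ are
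\begin{equation}\label{G12}
\xi\cdot\zeta-|\xi||\zeta|,\qquad
-\tfrac12|\xi||\zeta|\big(|\xi|-|\zeta+k|-|\zeta+k'|+|\zeta|\big),
\end{equation}
where $k,k'$ are the frequencies of $h$. The quadratic and cubic parts of $\N$ are
\begin{equation}\label{N23}
\begin{aligned}
\N^{(2)}&=\big(G_1(h)\psi,\ \tfrac12(|D|\psi)^2-\tfrac12|\nabla\psi|^2\big),\\
\N^{(3)}&=\big(G_2(h)\psi,\ -|D|\psi\,(h\Delta\psi+|D|(h|D|\psi))-\tfrac\tau2\dv(|\nabla h|^2\nabla h)\big).
\end{aligned}
\end{equation}

\subsection{Profiles}

Fix $0<\kappa\ll\delta\ll1$, depending only on $s$, and set
\[
\eps^2=\theta^{5/2-\delta},\qquad\theta_2=\theta^{1-\kappa},\qquad\Lambda=\lambda^{-1}(M+10)\log(1/\theta),
\]
where $\lambda>0$ is the numerical constant of Lemma \ref{unstable}. The other parameters are
\[
\begin{array}{c|cccccccc}
 &c&\Omega&\theta_0&\theta_1&\iota&q_0&\mathsf s&\mathsf r\\ \hline
\text{G}&1/2&\theta^{1/2}&0&2^{3/4}\theta_2&\sqrt2&\theta^{-1/2}&\theta^{5/4}&\theta^{5/2}\\
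\text{C}&3/2&c\theta&\theta&\theta^{5/4}&0&\theta^{1/2}&\theta&\theta^{19/8}
\end{array}
\]
Here $c$ is the speed of the packet and $\theta_1^{-1},\theta_2^{-1}$ are its dimensions. The long wave has slope $\mathsf s$, velocity $q_0\mathsf s$ and residual $\mathsf r$, and its frequency as seen from the packet is $\Omega$.

Put $Y=(\theta_1x_1,\theta_2x_2)$ and $\vartheta=\phi+x_1$. A \emph{profile} is a family, indexed by $\theta$, of functions of $x\in\R^2$, $(\phi,\beta,\gamma)\in\mathbb T^3$ and $T\in[0,\Lambda]$ of the form
\[
u=\sum_{m,l,j}u_{mlj}(T,Y)\,e^{im\vartheta+il(\beta+\theta_0x_1)+ij\gamma},
\]
where the sum is over a finite set independent of $\theta$. We denote the average in $\beta$ by $\E$. Spatial operators act in $x$ as usual, while $\p_t$ is replaced in $\Res$ by
\[
\D=-c\p_{x_1}+\Omega_1\p_\phi+\Omega\p_\beta+c\theta_2^2\p_\gamma+\eps^2\p_T .
\]
The constant $\Omega_1$, which is close to $c-1$, is fixed in \eqref{Om1}. A profile becomes a function of $(t,x)$ through the substitution
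\begin{equation}\label{subst}
(x,\phi,\beta,\gamma,T)\to(x-cte_1,\ \Omega_1t,\ \Omega t,\ c\theta_2^2t,\ \eps^2t).
\end{equation}

The terms with $m\ne0$ form the \emph{short} part of $u$, and those with a given $m$ its $m$-th harmonic. Their coefficients are measured by the Schwartz seminorms in $Y$. An \emph{envelope} is a profile with $m=0$ measured in the same way. Otherwise the terms with $m=0$ form the \emph{long} part, whose coefficients are measured by
\[
\|f\|_{p,n}=\big\|\mathcal F_Y^{-1}\big(\langle\eta\rangle^n|\hat f(\eta)|\big)\big\|_{L^p(dY)},\qquad n\ge0,
\]
for a specified $p\in\{2,4,\infty\}$. For these $p$ the norms are monotone in $|\hat f|$. In all cases we include all $T$-derivatives and take the supremum in $T$.

A profile is \emph{bounded} if each of its seminorms is $\lesssim\theta^{-\varepsilon'}$ for every $\varepsilon'>0$. Powers of $\Lambda$ are therefore harmless. We write $u=O(\theta^a)$, or $O_p(\theta^a)$ for long profiles, if $\theta^{C\kappa-a}u$ is bounded for an absolute constant $C$. For long profiles $O$ means $O_\infty$, and the same notation is used for operators. We write $u\equiv v$ if $u-v$ and all its derivatives are $\lesssim\theta^M$ in $L^2(dx)$.

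The following rules are immediate from the definitions. They hold for Banach space valued profiles as well.
\begin{enumerate}
\item[(R1)] On long profiles, multilinear operators with bounded symbols obey H\"older's inequality in $p$. Also $O_2(1)\subset O_4(1)\subset O_\infty(1)$ and $\nabla=O(\theta)$.
\item[(R2)] A long $O_\infty(1)$ profile times a short $O(1)$ profile is short and $O(1)$. A product of two short $O(1)$ profiles has short part $O(1)$ and long part $O_2(1)$.
\item[(R3)] On the $m$-th harmonic, $m\ne0$, the frequencies $|\xi-me_1|\ge\frac14$ contribute less than any power of $\theta$. A symbol that is smooth for $\xi\ne0$ may thus be modified there, and then acts on short profiles. Its Taylor expansion at $me_1$ gains $O(\theta)$ at each order.
\end{enumerate}
By Lemma \ref{DN}, each term in the series for $\N$, $B$ or $V$ is consequently bounded by the product of the sizes of its factors $\nabla h,\nabla\psi$. If one factor is short, the long part of the result obeys this bound with $p=2$. All factors below are at most $\theta^{1/2}$ times a bounded profile. So additional factors only improve a bound, and modulo $\equiv$ each series can be truncated at an order depending on $M$. We do this without comment.

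Finally, a \emph{bounded polynomial map} is a finite sum of real multilinear maps which send bounded profiles to bounded profiles, and which send $e^{\lambda T}\cdot$bounded in any one argument to $e^{\lambda T}\cdot$bounded. When a term $O(\theta^a)$ depends on unknown profiles, we mean that it is $\theta^{a-C\kappa}$ times such a map. The condition on $e^{\lambda T}$ is automatic for operations that are local in $T$. The only other operation that enters these maps is the one in Lemma \ref{inverse}.

\section{The Long Wave and its Quadratic Terms}\label{s:long}

For a long profile $w=(h,\psi)$ we write $[w]=(\nabla h,q_0^{-1}\nabla\psi)$.

\subsection{Candidate for the trap}

For integers $l\ge1$ and $\alpha,\alpha'\in(-1,1)$ define, in case G,
\[
\bar x=\theta x,\qquad\Xi_l(\alpha)=l^2(\cos\alpha,\sin\alpha),\qquad
\Theta_l=l^3(\cos\alpha+\cos\alpha')(1+\cos(\alpha-\alpha')),
\]
and, in case C,
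\[
\bar x=(\theta^{3/2}x_1,\theta x_2),\qquad\Xi_l(\alpha)=\big(c^{-1}(l^2+\alpha^2)^{3/4},\alpha\big),\qquad\Theta_l=-\tfrac32l^2 .
\]
The arcs $\Xi_l$ have nonzero curvature, and $\Theta_l$ does not vanish. Let $U_2=\frac14\bar x_2^2-\bar x_1^2$ in case G and $U_2=\frac34\bar x_2^2$ in case C. In both cases
\[
\theta^{2-4\kappa}U_2=\tfrac c2\theta_2^2(Y_2^2-\iota Y_1^2).
\]
Fix an integer $n_0\ge1/\kappa$.

\begin{lem}\label{jet}
There are finitely many $F_l\in C_c^\infty(-1,1)$ such that
\[
U_0(\bar x)=\sum_l\iint\Theta_l(\alpha,\alpha')F_l(\alpha)\overline{F_l(\alpha')}\,e^{i(\Xi_l(\alpha)-\Xi_l(\alpha'))\cdot\bar x}\,d\alpha\,d\alpha'
\]
satisfies $|U_0-U_0(0)-U_2|\lesssim|\bar x|^{n_0}$.
\end{lem}

\begin{proof}
Consider real jets of order $n_0$ at the origin, modulo constants. If $F_l$ is a unit mass at $\alpha$ plus a mass $z\in\mathbb C$ at $\alpha'$, its contribution is $2\Theta_l\re(\bar ze^{i\xi\cdot\bar x})$ with $\xi=\Xi_l(\alpha)-\Xi_l(\alpha')$. For each $l$ these $\xi$ fill a set with nonempty interior. The corresponding jets therefore span, since a polynomial vanishing on such a set is zero. Choosing one of them for each of $l=1,2,\dots$ in turn, we obtain a basis. Every real multiple of a basis element is attained by scaling $z$, so the jet of $U_2$ is attained by point masses.

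The jet depends on $F_l$ only through finitely many integrals against smooth functions. The image of $C_c^\infty$ under these integrals is a closed subspace, so it contains the values taken by point masses.
\end{proof}

Choose $\chi\in C_c^\infty(-1,1)$ with integral one and vanishing moments of orders $1,\dots,n_0$. For $|\alpha|,|\rho|<1$ let $k=k_l(\alpha,\rho)$ be the solution of size $\theta$ of
\[
\omega(k)-ck_1=l\Omega+\eps^2\theta^\kappa\rho
\]
with direction $(\cos\alpha,\sin\alpha)$ in case G, and with $k_2=\theta\alpha$ in case C. By the implicit function theorem,
\begin{equation}\label{kl}
k\cdot x=-l\theta_0x_1+\big(\Xi_l(\alpha)+\theta^{1/2}\Xi_l'(\alpha,\rho)\big)\cdot\bar x
\end{equation}
for some $\Xi_l'$ bounded in $C^\infty$. Define
\[
H_l=\mathsf s\,\theta^{-1-2\kappa}\iint F_l(\alpha)\chi(\rho)e^{i(k\cdot x-\theta^\kappa\rho T)}\,d\alpha\,d\rho,
\]
\[
w^0=(h^0,\psi^0)=2\re\sum_le^{-il\beta}\big(H_l,-iq(D)H_l\big).
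\]
Then $(\D-\mathcal L)w^0=0$ and $\E w^0=0$. Put $B^0=|D|\psi^0$, and define the real profiles $S$ and $U$ by
\begin{equation}\label{SU}
\begin{gathered}
\Omega\p_\beta S=\p_1\psi^0+\tfrac12\D B^0,\qquad \E S=0,\\
U=-B^0\p_1h^0-\nabla\psi^0\cdot\nabla S-\tfrac34\tau(\p_1h^0)^2 .
\end{gathered}
\end{equation}

\begin{lem}\label{trap}
We have
\begin{equation}\label{w0}
\begin{aligned}
[w^0]&=O_2(\theta^{1/4}),\ O_4(\theta^{5/4}),\ O_\infty(\theta^{5/4})&&\text{in case G},\\
[w^0]&=O_2(\theta^{3/8}),\ O_4(\theta^{15/16}),\ O_\infty(\theta)&&\text{in case C}.
\end{aligned}
\end{equation}
Moreover $S=O(\theta^{1/4})$ in case G, $S=O(\theta^{1/2})$ in case C, and $U=O(\theta^2)$. As a multiplication operator on envelopes,
\begin{equation}\label{EU}
\E U=\theta^{2-4\kappa}U_0(0)+\tfrac c2\theta_2^2(Y_2^2-\iota Y_1^2)+O(\theta^{5/2}).
\end{equation}
\end{lem}

\begin{proof}
Up to factors $\theta^{C\kappa}$, the $Y$-frequencies of $H_l$ lie in a strip of area $d=\eps^2/\theta^{1/2}$ in case G and $d=\eps^2/\theta_1$ in case C. On it the Fourier transform of $[w^0]$ is at most $\mathsf s/d$. This gives the bounds for $p=2,\infty$, and those for $S$ and $U$.

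For $p=4$, majorize $F_l$ and $\chi$ by smooth nonnegative functions. By \eqref{kl} and the curvature of $\Xi_l$, the resulting integral is $\lesssim\langle\bar x\rangle^{-1/2}$, so it is bounded in $L^p(d\bar x)$ for all $p>4$. Interpolating with the $L^2$ bound loses an arbitrarily small power of $\theta$. Passing from $d\bar x$ to $dY$ gives the factor $\theta^{-1/16}$ in case C.

Only products with equal $l$ contribute to $\E U$. In case G, a plane wave in $H_l$ enters $B^0$, $\nabla\psi^0$ and $\nabla S$ with the factors $-i\omega$, $qk$ and $-qk_1k/\omega$, the last up to a relative error $\theta^{1/2}$. To that accuracy, a pair $k,k'$ contributes
\[
\omega(k)(k_1+k_1')\Big(1+\frac{k\cdot k'}{|k||k'|}\Big)\approx\theta^{3/2}\Theta_l .
\]
In case C the first two terms of $U$ are $O(\theta^{5/2})$, and the third contributes $\theta^2\Theta_l$ with the same accuracy. By \eqref{kl} and the choice of $\chi$, we obtain $\E U=\theta^{2-4\kappa}U_0(\bar x)$ up to $\theta^{5/2-C\kappa}$ times a function whose derivatives grow at most polynomially in $Y$. Since $|\bar x|\lesssim\theta^\kappa|Y|$, Lemma \ref{jet} gives \eqref{EU}.
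\end{proof}

\subsection{Corrections to the long wave}

\begin{lem}\label{inverse}
There is a linear map $f\mapsto v=\mathcal If$ on real long profiles such that, for $f=O_2(1)$, we have $(\D-\mathcal L)v\equiv\mathsf r\,(f_1,q_0f_2)$ and
\begin{equation}\label{v}
\begin{aligned}
\theta^{-\delta/2}[v]&=O_2(\theta),\ O_4(\theta^{7/4}),\ O_\infty(\theta^2)&&\text{in case G},\\
\theta^{-\delta/2}[v]&=O_2(\theta^{7/8}),\ O_4(\theta^{19/16}),\ O_\infty(\theta^{3/2})&&\text{in case C}.
\end{aligned}
\end{equation}
In both cases $\E\p_1v_2=O_\infty(\theta^{5/2})$. Also $\|v\|_{L^2(dx)}\lesssim\theta^{\delta-7/2}$ in case G and $\|v\|_{L^2(dx)}\lesssim\theta^{\delta-9/4}$ in case C. These bounds persist when $f$ and $v$ both carry the weight $e^{\lambda T}$.
\end{lem}

\begin{proof}
Discard the spatial frequencies $|k|>\theta^{1-2\kappa}$ of $f$, which are negligible. Extend $f$ smoothly to $T<0$, so that it vanishes for $T\le-1$, by Seeley's linear extension \cite{Seeley} of $f|_{0\le T\le1}$. Then solve by Duhamel's formula from $T=-1$. We suppress factors $\theta^{-C\kappa}$ below.

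For fixed $(l,j)$ and $k$, the system diagonalizes into equations
\[
(\eps^2\p_T+ip)z=F,\qquad p=l\Omega+jc\theta_2^2-ck_1\pm\omega(k).
\]
Estimating the Duhamel integral directly, and also after one integration by parts, we find
\[
|\p_T^nz(T)|\lesssim\frac1{\eps^2+|p|}\int_{-1}^T\big(|\p_T^nF|+|\p_T^{n+1}F|\big)\,dT' .
\]
This is compatible with the weight $e^{\lambda T}$. Since $|k|(1+q/q_0+q_0/q)\lesssim(\theta|k|)^{1/2}$, we get
\begin{equation}\label{mult}
|\widehat{[v]}|\lesssim\mathsf r\sum_\pm\frac{(\theta|k|)^{1/2}}{\eps^2+|p|}\tilde f,\qquad
|\hat v_2|\lesssim\mathsf r\sum_\pm\frac{q_0+q}{\eps^2+|p|}\tilde f,
\end{equation}
where $\langle\eta\rangle^n\tilde f$ is bounded in $L^2(d\eta)$ for every $n$. The $O_2$ bounds follow, because the first multiplier is at most $\theta\eps^{-2}$.

\emph{Case G.} If $l\ne0$, then $|p|\gtrsim\theta^{1/2}$ except near the circle $|k|=l^2\theta$. There, in the variable $k/\theta$, the level curves of $p/\theta^{1/2}$ are small smooth perturbations of circles, and the gradient is of order one. Let $F$ have spectrum in $\{|p|\le\theta^{1/2}d\}$, with $d$ small. The Cauchy-Schwarz inequality and the Stein-Tomas theorem \cite{Stein} on each level curve give $\|F\|_{L^6}+\|F\|_{L^\infty}\lesssim d^{1/2}\|F\|_{L^2}$. Hence $\|F\|_{L^4}\lesssim d^{3/8}\|F\|_{L^2}$. Summing over dyadic $d\ge d_0=\theta^{2-\delta}$, we obtain
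\[
[v]=O_4(\mathsf r\theta^{1/2}d_0^{-5/8}),\qquad[v]=O_\infty(\mathsf r\theta^{1/2}d_0^{-1/2}),
\]
which gives \eqref{v}.

If $l=0$, the first multiplier in \eqref{mult} is $\lesssim\theta^{1/2}$ for $|k|\ge\theta^3$. It is $\lesssim\theta^{-1/2}$ on the remaining disc, whose area in $\eta$ is $\theta^4$. So $\E[v]$ is $O_4(\mathsf r\theta^{1/2})$ and $O_\infty(\mathsf r\theta^{1/2})$. In particular $\E\nabla v_2=O_\infty(\mathsf r)$.

\emph{Case C.} For $|k|\ge\theta^{7/3}$ we have $q\lesssim q_0$ and $|\p_{k_1}p|\ge1$. Integrating first in $k_1$, and treating the disc $|k|\le\theta^{7/3}$ directly, gives
\[
\int\frac{(1+q/q_0)^2}{(\eps^2+|p|)^2}\,\frac{dk}{\theta_1\theta_2}\lesssim\frac{\theta\eps^{-2}+\theta^{14/3}\eps^{-4}}{\theta_1\theta_2}\lesssim\theta^{-15/4+\delta}.
\]
The $O_\infty$ bound follows by Cauchy-Schwarz, and the $O_4$ bound by interpolation. If $l=0$, then $|k_1|\lesssim|p|+\theta^{3/2}$. The second estimate in \eqref{mult} then gives $\E\p_1v_2=O_\infty(\mathsf rq_0\theta^{3/2-15/8})=O_\infty(\theta^{5/2})$.

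Finally, the diagonal entries of $e^{t\mathcal L}$ are at most $1$, and the others at most $t|k|$ and $t(g+\tau|k|^2)$. The two components of the forcing have $L^2(dx)$ norms $(\theta^{3/2},\theta)$ in case G and $(\theta^{5/4},\theta^{7/4})$ in case C. Integrating over $t\lesssim\Lambda\eps^{-2}$ gives the bounds in $L^2(dx)$.
\end{proof}

\begin{prop}\label{long}
There is a long profile $w^1$, independent of $\gamma$, with the following property. For $f$ bounded with $p=2$, the profile $w=w^0+w^1+\theta^{-\delta/4}\mathcal If$ satisfies the bounds \eqref{w0}, and
\begin{equation}\label{resw}
\Res(w)\equiv\theta^{-\delta/4}\,\mathsf r\operatorname{diag}(1,q_0)\big(f+O_2(\theta^{\delta/4})\big).
\end{equation}
The difference $(h',\psi')=w-w^0$ satisfies $\E\p_1\psi'=O(\theta^{5/2-\delta/4})$ and
\begin{equation}\label{w'}
\begin{aligned}
\nabla h'&=O(\theta^2),&\nabla\psi'&=O(\theta^{3/2})&&\text{in case G},\\
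\nabla h'&=O(\theta^{3/2}),&\nabla\psi'&=O(\theta^2)&&\text{in case C}.
\end{aligned}
\end{equation}
Also $\|w\|_{L^2(dx)}\lesssim\theta^{-4}$ in case G and $\|w\|_{L^2(dx)}\lesssim\theta^{-9/4}$ in case C.
\end{prop}

\begin{proof}
On long profiles, each term of $(\N_1,q_0^{-1}\N_2)$ is $q_0$ times an $O(1)$ multilinear expression of degree at least two in $[w]$. For the curvature terms this uses $q_0^{-1}\theta=q_0$ in case C. We put two factors in $O_4$ and the rest in $O_\infty$. In case C we take $w^1=0$ and obtain at once
\begin{equation}\label{res0}
\Res(w^0+w^1)\equiv\operatorname{diag}(1,q_0)\,O_2(\mathsf r).
\end{equation}

In case G the same count gives only $O_2(\theta^2)$ for $\N^{(2)}(w^0)$, and we set
\[
w^1=\mathcal If^1+\big(\E\N^{(2)}_2(w^0),0\big),\qquad\mathsf r\,(f^1_1,q_0f^1_2)=(1-\E)\N^{(2)}(w^0).
\]
We have $l^2+l'^2<(l+l')^2$, and $|l^2-l'^2|>(l-l')^2$ for $l\ne l'$. Thus $|p|\gtrsim\theta^{1/2}$ on the spectrum of $f^1$. By \eqref{mult}, $[w^1]=O_2(\theta^{5/2})$, and the second component of $\E w^1$ vanishes. The only quadratic residual left is $\D\E\N_2^{(2)}(w^0)-\E\N_1^{(2)}(w^0)$, in the first equation. Its first term is $O_2(\theta^{5/2})$. In the second, a pair $k,k'$ with the same $l$ and $\xi=k-k'$ has the symbol
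\[
-iq(k)(\xi\cdot k-|\xi||k|)-iq(k')(\xi\cdot k'+|\xi||k'|).
\]
This vanishes when $|k|=|k'|$. By \eqref{kl} it therefore gains a factor $\theta^{1/2}$, and the term is $O_2(\theta^{5/2})$ too. All remaining terms are $O_2(\theta^{13/4})$. So \eqref{res0} holds in case G as well.

By \eqref{v}, $[w-w^0]$ is smaller than the bounds \eqref{w0}. The nonlinear terms containing $\theta^{-\delta/4}\mathcal If$ are therefore $O_2(\theta^{-1/2+5/4+7/4+\delta/4})$ in case G and $O_2(\theta^{1/2+15/16+19/16})$ in case C. Both are $O_2(\mathsf r)$, which proves \eqref{resw}. The other claims follow from Lemma \ref{inverse}.
\end{proof}

\section{Cubic Terms}\label{s:cubic}

Throughout this section $w=(h,\psi)$ is as in Proposition \ref{long}, and $B,V$ are its velocities.

\subsection{Short waves riding on the long wave}

The shape derivative formula of Lannes \cite{Lannes} states that the variation of $G(h)\psi$ is $G(h)(\dot\psi-B\dot h)-\dv(V\dot h)$. For any $w$, whether or not it is a solution, this gives
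\begin{equation}\label{lin}
\Res'(w)\,\Gamma Z=\Gamma L_wZ,\qquad\Gamma=\begin{pmatrix}1&0\\B&1\end{pmatrix},
\end{equation}
\[
L_wZ=\begin{pmatrix}\D Z_1+\dv(VZ_1)-G(h)Z_2\\ \D Z_2+V\cdot\nabla Z_2+(g+\mathfrak a)Z_1-\tau\dv(\mathsf M\nabla Z_1)\end{pmatrix}.
\]
Here $\mathfrak a=\D B+V\cdot\nabla B$, and $\mathsf M$ is the Hessian of $\sqrt{1+|\cdot|^2}$ at $\nabla h$.

We decompose first harmonics along $\mathbf e_\pm=(1,\mp iq(D))$, and write $L^{\pm\pm}$ for the entries of $L_w$ in this basis. Let
\[
\mathcal H=\tfrac12(-\p_{Y_2}^2+Y_2^2-5)-\tfrac\iota2(-\p_{Y_1}^2+Y_1^2-1),
\]
and fix
\begin{equation}\label{Om1}
\Omega_1=c-1-\theta^{2-4\kappa}U_0(0)-\tfrac c2(5-\iota)\theta_2^2 .
\end{equation}

\begin{lem}\label{linear}
On the $m$-th harmonic, $m\ne0$, we have $L_w=L^{(m)}+O(\theta^{1/2})$, where
\[
L^{(m)}=\begin{pmatrix}-im&-|m|\\g+\tau m^2&-im\end{pmatrix}.
\]
On the first harmonic, $L^{--}=-2i+O(\theta^{1/2})$ and $L^{+-},L^{-+}=O(\theta^{5/4})$. On envelopes,
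\begin{equation}\label{conj}
e^{i(S-\vartheta)}L^{++}e^{i(\vartheta-S)}\equiv\Omega\p_\beta+\eps^2\p_T+c\theta_2^2(\p_\gamma+i\mathcal H)+\mathcal P,
\end{equation}
with $\mathcal P=O(\theta^{5/4}\Omega^{1/2})$ and $\E\mathcal P\E=O(\theta^{5/2-\delta/4})$.
\end{lem}

\begin{proof}
We have $\nabla h=O(\mathsf s)$, $V,B=O(q_0\mathsf s)$ and $\mathfrak a=O(\theta^{5/4})$. This gives the claims about $L^{(m)}$ and $L^{--}$.

For $\zeta$ near $e_1$ and $k,k'$ small, the first symbol in \eqref{G12} equals $-(k\wedge\zeta)^2/(\xi\cdot\zeta+|\xi||\zeta|)$. The second contains a second difference of $|\cdot|$. It is thus a bilinear form in $k,k'$ with smooth coefficients, and its leading part is $-\frac12k_2k_2'$. Integrating these multipliers in $\zeta$ against $\hat h$, we find on the first harmonic
\[
G(h)=|D|+G_1(h)+\tfrac12(\p_2h)^2+O(\theta^3),
\]
where $G_1(h)$ has the size of $\theta\nabla h$. Likewise
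\[
-\dv\mathsf M\nabla=-\Delta-\tfrac32(\p_1h)^2-\tfrac12(\p_2h)^2+O(\theta^3).
\]
The coordinates of $Z$ along $\mathbf e_\pm$ are $\frac12(Z_1\pm iq^{-1}Z_2)$. Expanding $q$ at $e_1$, where $q=1$, gives the bound on the off-diagonal entries and
\[
L^{++}=\D+i\omega(D)+V\cdot\nabla+\tfrac i2\mathfrak a+\ell(\nabla V)-\tfrac{3i}4\tau(\p_1h)^2+P_1+O(\theta^{5/2}).
\]
Here $\ell$ is a constant linear form. The operator $P_1$ is linear in $(\mathfrak a,\nabla h)$ and has $\theta$ times their size. By \eqref{w'}, $B-B^0=O(\theta^{3/2})$, and up to $O(\theta^{5/2})$,
\[
V=\nabla\psi^0+\nabla\psi'-B^0\nabla h^0,\qquad
\mathfrak a=\D B^0+\Omega\p_\beta(B-B^0),\qquad(\p_1h)^2=(\p_1h^0)^2 .
\]
With the same error we may replace $(V,\mathfrak a,h)$ by $(\nabla\psi^0,\D B^0,h^0)$ in $\ell$ and $P_1$. On envelopes,
\[
\omega(e_1+D)=1+cD_1+\omega_2(D)+O(\theta^3),\qquad\omega_2(k)=\tfrac c2\big((c-1)k_1^2+k_2^2\big),
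\]
and the term $cD_1$ cancels the transport in $\D$.

Now conjugate by $e^{-iS}$. By \eqref{SU} this removes $i\p_1\psi^0+\frac i2\D B^0$. The term $\eps^2\p_TS$, the terms of $\omega_2$ quadratic in $S$, and the change in $P_1$ are all $O(\theta^{5/2})$. Up to this error, the left side of \eqref{conj} is the sum of
\begin{equation}\label{mainpart}
\Omega\p_\beta+\eps^2\p_T+c\theta_2^2\p_\gamma+i\big(\Omega_1-c+1+\omega_2(D)+\E U\big)
\end{equation}
and the following terms:
\begin{itemize}
\item $\nabla\psi^0\cdot\nabla+\ell(\nabla^2\psi^0)+P_1+[\omega_2(D),S]$, which is $O(\theta^{7/4})$ and linear in $w^0$;
\item multiplication by $i(U-\E U)+\frac i2\Omega\p_\beta(B-B^0)=O(\theta^2)$;
\item multiplication by $i\p_1\psi'$.
\end{itemize}
The first two have zero average in $\beta$. The third has the required bounds by Proposition \ref{long}. By \eqref{EU} and \eqref{Om1}, the operator \eqref{mainpart} equals the first three terms on the right of \eqref{conj}, up to $O(\theta^{5/2})$ and, in case C, up to $\frac{3i}8D_1^2$. This last operator is $O(\theta^2)$, and it is $O(\theta_1^2)=O(\theta^{5/2})$ on the range of $\E$.
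\end{proof}

\subsection{The reduced system}

We first recall Stokes' calculation for a constant amplitude $A$, with $(g,\tau)=(1,0)$ or $(0,1)$. By \eqref{G12} and \eqref{N23}, the wave $2\re(Ae^{i\vartheta}(1,-i))$ produces the second harmonic $(0,-A^2)e^{2i\vartheta}$ in $\N^{(2)}$. This equals $L^{(2)}$ applied to $\nu_2A^2e^{2i\vartheta}(1,-i)$, where $\nu_2=(2-g-4\tau)^{-1}$. With this correction included, the cubic part of the first harmonic of $\N$ is
\[
\big(-i(2\nu_2+1),\ \tfrac32\tau-1\big)|A|^2Ae^{i\vartheta}.
\]
Its coordinate along $\mathbf e_+$ is $-i\nu|A|^2Ae^{i\vartheta}$, where $\nu=\nu_2+1-\frac34\tau$. Thus $\nu=2$ in case G and $\nu=-\frac14$ in case C.

Let $\varphi_n$ be the normalized Hermite functions. The operator $\p_\gamma+i\mathcal H$ has the eigenvalue $i(j+n-2-\iota n_1)$ on $e^{ij\gamma}\varphi_{n_1}(Y_1)\varphi_n(Y_2)$. Its kernel consists of the sums
\begin{equation}\label{kernel}
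\sum_nb_n(T,Y_1)\,\varphi_n(Y_2)\,e^{-i(n-2)\gamma},
\end{equation}
where $b_n$ is arbitrary in case C and is a multiple of $\varphi_0(Y_1)$ in case G. Let $\Pi$ be the orthogonal projection onto this kernel. The nonzero eigenvalues have modulus $\gtrsim(1+n_1)^{-1}$. Hence $\p_\gamma+i\mathcal H$ has a bounded inverse on the envelopes in $\ker\Pi$.

Our unknown is $\bx=(a,\by)$ with $\by=(A^\perp,A^\sim,Z',f)$, where
\begin{itemize}
\item $a$ and $A^\perp$ are envelopes independent of $\beta$, with $\Pi a=a$ and $\Pi A^\perp=0$;
\item $A^\sim$ is an envelope with $\E A^\sim=0$;
\item $Z'$ is a real short profile whose first harmonic lies along $\mathbf e_-$;
\item $f$ is the long profile of Proposition \ref{long}, measured with $p=2$.
\end{itemize}
With $R=c\theta_2^2\eps^{-2}\ge\theta^{-1/4}$ and $A=a+R^{-1/2}A^\perp$, we define
\begin{equation}\label{ansatz}
\begin{aligned}
u[\bx]&=w+\Gamma Z,\\
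Z&=2\re\Big(\mathbf e_+e^{i(\vartheta-S)}\big(\eps A+\eps^2\Omega^{-1/2}A^\sim\big)+\eps^2\nu_2A^2e^{2i\vartheta}(1,-i)\Big)+\theta^{\delta/4}\eps^2Z' .
\end{aligned}
\end{equation}

\begin{prop}\label{reduced}
There is a bounded polynomial map $\mathcal F$, commuting with translations in $\gamma$, with the following property. If $\bx$ is bounded and
\[
\mathcal G(\bx):=\big(\p_Ta+i\nu\Pi(|a|^2a),\ \by\big)+\theta^{\delta/8}\mathcal F(\bx)
\]
is $\theta^{M+10}$ times a bounded profile, then $\Res(u[\bx])\equiv0$.
\end{prop}

\begin{proof}
Expanding in $Z$ and using \eqref{lin}, we have
\begin{equation}\label{split}
\Res(u[\bx])\equiv\Res(w)+\Gamma\big(L_wZ-\N^{(2)}(Z)-\N^{(3)}(Z)+\mathcal R\big).
\end{equation}
Each term of $\mathcal R$ has either at least four factors $Z$, or at least two factors $Z$ and a long factor of size $O(\theta^{3/4})$. The harmonics $\pm1$ of $Z$ are $O(\eps)$ and the others are $O(\eps^2)$. Hence $\mathcal R=O(\theta^{3/4}\eps^2)$, and the first harmonic of $\mathcal R$ is $O(\theta^{3/4}\eps^3)$. We examine the long part of \eqref{split}, and then the short part of the bracket.

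\emph{The long part.} Both symbols of $\N^{(2)}$ vanish at opposite frequencies, so the long part of $\N^{(2)}(Z)$ is $O_2(\theta\eps^2)$. The long part of the bracket is thus $O_2(\theta^{3/4}\eps^2)$. This is $O_2(\mathsf r\min(1,q_0))$. By \eqref{resw}, the long part of \eqref{split} becomes $f+O_2(\theta^{\delta/4})$ after division by $\theta^{-\delta/4}\mathsf r\operatorname{diag}(1,q_0)$.

\emph{The harmonics $|m|\ge2$ and the $\mathbf e_-$ coordinate.} The first harmonic of $Z$ is $\eps Ae^{i\vartheta}(1,-i)+O(\theta^{1/4}\eps)$. By (R3) and Stokes' calculation, the terms in $A^2$ cancel up to $O(\theta^{1/4}\eps^2)$. The entry $L^{-+}$ contributes $O(\theta^{5/4}\eps)=O(\theta^{\delta/2}\eps^2)$. After division by $\theta^{\delta/4}\eps^2$ we are left with $L^{(m)}$, or $-2i$, applied to the corresponding part of $Z'$, plus $O(\theta^{\delta/4})$. For $|m|\ge2$, $\det L^{(m)}=\omega(me_1)^2-m^2$ is bounded away from zero.

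\emph{The $\mathbf e_+$ coordinate.} After multiplication by $e^{i(S-\vartheta)}$, this equals
\[
\big(\Omega\p_\beta+\eps^2\p_T+c\theta_2^2(\p_\gamma+i\mathcal H)+\mathcal P\big)\big(\eps A+\eps^2\Omega^{-1/2}A^\sim\big)+i\nu\eps^3|A|^2A+O(\theta^{\delta/4}\eps^3),
\]
by Lemma \ref{linear} and Stokes' calculation. Recall that $\theta^{5/4}=\theta^{\delta/2}\eps$. Applying $1-\E$ and dividing by $\eps^2\Omega^{1/2}$ gives $\p_\beta A^\sim+O(\theta^{\delta/2})$. Applying $\E$ and dividing by $\eps^3$ gives
\[
\p_TA+R(\p_\gamma+i\mathcal H)A+i\nu|A|^2A+O(\theta^{\delta/4}).
\]
Its image under $\Pi$ is $\p_Ta+i\nu\Pi(|a|^2a)+O(\theta^{\delta/4})$. Its image under $R^{-1/2}(1-\Pi)$ is $(\p_\gamma+i\mathcal H)A^\perp+O(\theta^{\delta/4})$.

We now apply the bounded inverses of $L^{(m)}$, $-2i$, $\p_\beta$ and $\p_\gamma+i\mathcal H$ to the respective components. Since $C\kappa\le\delta/8$, the result has the form $\mathcal G(\bx)$. No step depends explicitly on $\gamma$.
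\end{proof}

\subsection{Instability of the trapped packet}

Let $I_{nn'}=\int\varphi_2^2\varphi_n\varphi_{n'}$. Put $\varrho=\int\varphi_0^4$ in case G and $\varrho=\varphi_0(Y_1)^2$ in case C. Then
\[
a_*=e^{-i\nu\varrho I_{22}T}\varphi_0(Y_1)\varphi_2(Y_2)
\]
is bounded and solves $\p_Ta+i\nu\Pi(|a|^2a)=0$. Let $\mathcal A$ be the linearization of this equation at $a_*$. The eigenvalue calculation below is the one behind \cite{ZAKP}.

\begin{lem}\label{unstable}
Let $\lambda=\dfrac{3\sqrt{23}\,|\nu|\max\varrho}{1024\sqrt{2\pi}}$.
\begin{enumerate}
\item[(i)] The solution operator of $\mathcal Ab=F$, $b|_{T=0}=0$, preserves the class $e^{\lambda T}\cdot$bounded. It also preserves the class of bounded profiles independent of $\gamma$.
\item[(ii)] There is a solution $b_*$ of $\mathcal Ab_*=0$ such that $e^{-\lambda T}b_*$ is bounded and $\|b_*(T,\gamma)\|_{L^2(dY)}\gtrsim(1+T)^{-1}e^{\lambda T}$ for all $\gamma$.
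\end{enumerate}
\end{lem}

\begin{proof}
Write $e^{i\nu\varrho I_{22}T}b$ in the form \eqref{kernel}. The equation $\mathcal Ab=0$ becomes
\[
i\p_Tb_n=\nu\varrho\big((2I_{nn}-I_{22})b_n+I_{n,4-n}\overline{b_{4-n}}\big),
\]
where the last term is absent for $n>4$. Gaussian integration gives
\[
\begin{array}{c|ccccccc}
nn'&00&11&22&33&44&13&04\\ \hline
\sqrt{2\pi}\,I_{nn'}&\frac38&\frac7{16}&\frac{41}{64}&\frac{51}{128}&\frac{329}{1024}&\frac{15}{32\sqrt6}&\frac9{64\sqrt6}
\end{array}
\]
The modes $n>4$ only rotate. The mode $n=2$, which is the only one independent of $\gamma$, has a nilpotent generator. Up to the factor $\nu\varrho/\sqrt{2\pi}$, the operator $i\p_T$ acts on $(b_1,\overline{b_3})$ and $(b_0,\overline{b_4})$ by
\[
\frac1{64}\begin{pmatrix}15&5\sqrt6\\-5\sqrt6&-10\end{pmatrix},\qquad
\frac1{512}\begin{pmatrix}56&12\sqrt6\\-12\sqrt6&-1\end{pmatrix}.
\]
The eigenvalues are $0,\frac5{64}$ and $(55\pm3i\sqrt{23})/1024$. Derivatives in $Y_1$ of the propagator cost only powers of $T\le\Lambda$, and (i) follows. For (ii), start from $\varphi_0(Y_1)$ times the growing eigenvector and integrate over $|Y_1|\le(1+T)^{-1/2}$.
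\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $\mathcal G_0(b,\by)=(\mathcal Ab,\by)$, and let $\mathcal J$ be its right inverse from Lemma \ref{unstable}. Suppose that $\bx$ and $\bx+\mathbf d$ both differ from $(a_*,0)$ by $\theta^{\delta/8}\cdot$bounded. By multilinearity,
\[
\mathcal G(\bx+\mathbf d)-\mathcal G(\bx)-\mathcal G_0\mathbf d
\]
is then smaller than $\mathbf d$ by a factor $\theta^{\delta/8}$, with or without the weight $e^{\lambda T}$.

Start from $(a_*,0)$ and iterate $\bx\mapsto\bx-\mathcal J\mathcal G(\bx)$. The iterates are independent of $\gamma$, so each step improves $\mathcal G$ by $\theta^{\delta/8}$. After finitely many steps we reach a profile $\bx^-$ that satisfies the hypothesis of Proposition \ref{reduced}.

Next start from $\bx^-+\theta e^{-\lambda\Lambda}(b_*,0)$ and iterate $\bx\mapsto\bx-\mathcal J(\mathcal G(\bx)-\mathcal G(\bx^-))$. After $n$ steps, $\mathcal G(\bx)-\mathcal G(\bx^-)$ is $\theta^{1+(n+1)\delta/8}e^{\lambda(T-\Lambda)}\cdot$bounded. We thus reach a second profile $\bx^+$ that satisfies the same hypothesis, with
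\begin{equation}\label{diff}
\bx^+-\bx^-=\theta e^{-\lambda\Lambda}(b_*,0)+\theta^{1+\delta/8}e^{\lambda(T-\Lambda)}\cdot\text{bounded}.
\end{equation}
Let $t_*=\Lambda\eps^{-2}$. Define $u^\pm$ from $u[\bx^\pm]$ by \eqref{subst}, after removing the negligible frequencies outside a large fixed ball.

Claim (i) follows from Proposition \ref{reduced}, \eqref{diff} and $e^{-\lambda\Lambda}=\theta^{M+10}$. Claim (ii) follows from Proposition \ref{long} and \eqref{ansatz}. By \eqref{ansatz} and \eqref{diff}, the first harmonic of $h^+-h^-$ at $T=\Lambda$ is
\[
\theta\eps e^{i\vartheta}\big(e^{-\lambda\Lambda}b_*+\theta^{\delta/8}\cdot\text{bounded}\big).
\]
Its $L^2(dx)$ norm is $\gtrsim\theta\eps(\theta_1\theta_2)^{-1/2}\Lambda^{-1}\gg\theta^2$. Different harmonics have disjoint spectra up to negligible errors, so (iv) holds.

For (iii), let $\sigma=s-s_c$. By \eqref{scale},
\[
\|u^K\|_{X^s}\lesssim K^\sigma\big(\|h\|_{\dot H^{2+\sigma}}+\|\psi\|_{\dot H^{s}}\big)+K^{-3/2}\|u\|_{L^2}.
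\]
The last term tends to zero by Proposition \ref{long}. Since $\theta^{s_c-1}q_0=\theta$, the long part contributes to the bracket at most $\theta^{1-C\kappa}(\theta_1\theta_2)^{-1/2}$ times the $O_2$ bound in \eqref{w0}. In both cases this is $\theta^{1/4-C\kappa}$. The short part contributes $\theta^{-C\kappa}\eps(\theta_1\theta_2)^{-1/2}$. Therefore
\[
\|(u^\pm)^K\|_{X^s}\lesssim o(1)+\begin{cases}\theta^{\frac14-5\sigma-\delta}&\text{in case G},\\ \theta^{\frac18-\frac53\sigma-\delta}&\text{in case C}.\end{cases}
\]
For small $\delta$ this tends to zero when $\sigma<\frac1{20}$ and $\sigma<\frac3{40}$, respectively.
\end{proof}

\section{Breakdown of H\"older Regularity of the Flow Map}\label{s:proof}

Smooth solutions of \eqref{ww} are unique \cite{ABZ,ABZg}. Apart from this, we need only a crude bound on exact solutions over a very short time.

\begin{lem}\label{short}
For each $k$ there is $C_k$, independent of $M$, such that the following holds for small $\theta$. Let $u$ be a smooth solution of the rescaled system on $[0,1]$ with $u(0)=u^\pm(t')$ for some $t'\in[0,t_*]$. Then, for $0\le t\le\theta^{C_k}$,
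\[
\|u(t)\|_{H^k}\le\theta^{-C_k},\qquad\|\widehat{\nabla h}(t)\|_{L^1}\lesssim\theta^{1/2}.
\]
\end{lem}

\begin{proof}
It suffices to prove the first bound together with $\|\widehat{\nabla h}\|_{L^1}\le c_0$ for a small constant $c_0$. The second bound then follows by integrating the equation over a shorter time.

\emph{Case G.} Let
\[
\|u\|_\rho=\|e^{\rho|\xi|}\widehat{\nabla u}\|_{L^1}+\theta^6\|e^{\rho|\xi|}\langle\xi\rangle\hat u\|_{L^2}.
\]
By Proposition \ref{approx}, $\|u(0)\|_1\to0$. By \eqref{symb}, on a small ball the map $\mathcal L+\N$ is Lipschitz from $\|\cdot\|_\rho$ to $\|\cdot\|_{\rho'}$ with constant $C/(\rho-\rho')$, uniformly in $\theta$ and $0<\rho'<\rho\le1$. The abstract Cauchy-Kovalevskaya theorem \cite{Nishida} gives a solution with $\|u\|_{1/2}\le c_0$ on a time interval independent of $\theta$. By uniqueness it is the given one.

\emph{Case C.} We run the usual energy argument with time derivatives, keeping the constants polynomial. We may assume $k=(3n+1)/2$ with $n\ge10$. Let $u_j=(h_j,\psi_j)=\p_t^ju$. Below, $P$ denotes polynomials depending only on $k$, and we work on an interval where $\|\widehat{\nabla h}\|_{L^1}\le c_0(k)$.

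The Sobolev product rules apply to multilinear operators with bounded symbols. Only boundedly many factors in each term carry derivatives, so the series of Lemma \ref{DN} can be summed. Induction on $j$ gives
\begin{equation}\label{uj}
\|u_j\|_{X^{k'-3j/2}}\le P(\|u\|_{X^{k'}}),\qquad j\le n,\quad k'\in\{k,k-\tfrac12\}.
\end{equation}
In $\p_t^j\N$, the only terms that lose the full $\frac32$ derivatives are $(G(h)-|D|)\psi_j$ and the curvature terms containing $h_j$, when $u_j$ has the highest frequency. These carry a factor $\nabla h$. All other terms lose at most one derivative. Hence, for $j<n$,
\[
\|u_{j+1}-\mathcal Lu_j\|_{X^{k-3(j+1)/2}}\le Cc_0\|u_j\|_{X^{k-3j/2}}+P(\|u\|_{X^{k-1/2}}).
\]
As $\mathcal L$ is elliptic, it follows that
\begin{equation}\label{ell}
\|u\|_{X^k}\le C\|u_n\|_{X^{1/2}}+P(\|u\|_{X^{k-1/2}}).
\end{equation}

Now use \eqref{lin} at $u$, with $\D=\p_t$, and put $Z=\Gamma^{-1}u_n$. Differentiating the equation $n$ times shows that $\Gamma L_uZ$ consists of terms in $u_0,\dots,u_{n-1}$ only. Since $u_{n-1}\in X^2$, \eqref{uj} gives $\|L_uZ\|_{X^{1/2}}\le P(\|u\|_{X^k})$. Let
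\[
\mathcal E=(Z_2,G(h)Z_2)+\tau(\mathsf M\nabla Z_1,\nabla Z_1)\sim\||D|^{1/2}Z_2\|_{L^2}^2+\|\nabla Z_1\|_{L^2}^2 .
\]
In $d\mathcal E/dt$ the two terms $\tau(GZ_2,\dv\mathsf M\nabla Z_1)$ cancel. The term $(Z_2,(\p_tG)Z_2)$ is controlled by \eqref{symb}, and the transport of $Z_1$ by integration by parts. For the transport of $Z_2$, let $\Phi$ be its harmonic extension and let $W=(V,V\cdot\nabla h)$, a field tangent to the surface. Then
\[
(GZ_2,V\cdot\nabla Z_2)=\int_{z<h}\nabla W(\nabla\Phi,\nabla\Phi)-\tfrac12(\dv W)|\nabla\Phi|^2,
\]
which is at most $C\|\nabla W\|_{L^\infty}\mathcal E$ in absolute value. The other terms are of lower order, so $|d\mathcal E/dt|\le P(\|u\|_{X^k})$.

By \eqref{uj} we may replace $\|u_n\|_{X^{1/2}}$ by $\mathcal E^{1/2}$ in \eqref{ell}. Put $y(t)=\sup_{[0,t]}\|u\|_{X^k}$. Interpolation gives $\|u(t)-u(0)\|_{X^{k-1/2}}\le t^{1/3}P(y)$. Therefore
\[
y(t)\le P\big(y(0)+t^{1/3}P(y(t))\big),\qquad
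\|\widehat{\nabla h}(t)\|_{L^1}\le C\theta^{1/2}+tP(y(t)).
\]
Since $y(0)\le\theta^{-6}$, a continuity argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (a) and (b) hold. We may assume $N\ge4$. Let $\mathcal S(t)$ be the flow of the rescaled system, and $\mathcal S_1(t)$ its first component. For small $\theta$ we have $1\le t_*\le\varpi T_0$. If $u_0^K,\tilde u_0^K\in\mathcal B^s_r$, then \eqref{scale} turns (b) into
\begin{equation}\label{holder}
\|\mathcal S_1(t)u_0-\mathcal S_1(t)\tilde u_0\|_{H^{-N}}\le\theta^{-A_1}\|u_0-\tilde u_0\|_{H^N}^\mu,\qquad0\le t\le t_*,
\end{equation}
where $A_1$ depends only on $N$.

Fix an integer $n\ge2/\mu$ and apply Lemma \ref{short} with $k=N+2n$. The equation expresses each time derivative through at most two space derivatives. By Lemma \ref{DN} and Proposition \ref{approx}, the first $n$ time derivatives of $\mathcal S(t)u^\pm(t')$ and of $u^\pm(t'+t)$ are therefore bounded in $H^N$ by a power of $\theta^{-1}$ independent of $M$. At $t=0$ they agree up to $\theta^M$ times such a power. Taylor's formula gives
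\begin{equation}\label{step}
\|\mathcal S(t)u^\pm(t')-u^\pm(t'+t)\|_{H^N}\le\theta^{-A_2}(t^n+\theta^M)
\end{equation}
for $0\le t\le\min(\theta^{A_2},t_*-t')$, with $A_2$ independent of $M$.

Choose $A_3$ large in terms of $A_1$ and $A_2$, and only now fix $M=nA_3$. Divide $[0,t_*]$ into $J\le\theta^{-A_3-3}$ equal steps of length $t_1\le\theta^{A_3}$, and put $t_j=jt_1$.

We check that \eqref{holder} applies to the data $u^\pm(t_j)$ and $\mathcal S(t_1)u^\pm(t_j)$. After the scaling \eqref{scale}, the former tend to zero in $X^s$ by Proposition \ref{approx}(iii). In case G they also satisfy $\|B\|_{L^\infty}\lesssim K^{-1/2}$ by (ii) and Lemma \ref{DN}, and $\|h\|_{H^s}\lesssim K^{1/2}\|h\|_{H^{s-1/2}}$ by the Fourier support. So they lie in $\mathcal B^s_r$. By \eqref{step}, the same holds for the latter when $j<J$.

By uniqueness, $\mathcal S(t_*-t_j)=\mathcal S(t_*-t_{j+1})\mathcal S(t_1)$ on these data. Hence
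\[
\mathcal S_1(t_*)u^\pm(0)-h^\pm(t_*)=\sum_{j=0}^{J-1}\Big(\mathcal S_1(t_*-t_{j+1})\mathcal S(t_1)u^\pm(t_j)-\mathcal S_1(t_*-t_{j+1})u^\pm(t_{j+1})\Big).
\]
Since $\mu M\ge2A_3$, estimates \eqref{holder} and \eqref{step} bound the $H^{-N}$ norm of this sum by
\[
2J\theta^{-A_1-A_2+2A_3}\le2\theta^{A_3-A_1-A_2-3}\le\theta^3 .
\]
By \eqref{holder} and Proposition \ref{approx}(i), we also have $\|\mathcal S_1(t_*)u^+(0)-\mathcal S_1(t_*)u^-(0)\|_{H^{-N}}\le\theta^3$. Together these give
\[
\|h^+(t_*)-h^-(t_*)\|_{H^{-N}}\le3\theta^3 .
\]
For small $\theta$ this contradicts Proposition \ref{approx}(iv).
\end{proof}

\end{document}
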